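\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{Minimal mass blowup for the mass critical biharmonic Schr\"odinger equation in dimensions one to four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the focusing mass critical fourth-order Schr\"odinger equation
\[
iu_t=\Delta^2u-|u|^{8/d}u,\qquad x\in\R^d,\quad 1\le d\le4.
\]
We first prove that every ground state $Q$ is radial, up to translation, and nondegenerate. We then construct $H^2$ solutions with the minimal mass $\|u\|_2=\|Q\|_2$ that blow up at a finite time $T$, with $\|\Delta u(t)\|_2\sim(T-t)^{-1}$. Finally, we show without symmetry assumptions that every $H^2$ solution of this mass that blows up in finite time has the same asymptotic form.
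\end{abstract}

\section{Introduction}
This paper deals with the biharmonic nonlinear Schr\"odinger equation
\begin{equation}\label{eq}
\begin{cases}
i\partial_tu=\Delta^2u-|u|^qu,\qquad q=8/d,\\
u(t_0,x)=u_0(x),\quad u:I\times\R^d\to\mathbb C,
\end{cases}
\end{equation}
where $1\le d\le4$. We write $p=q+2$. Fourth-order dispersion enters the modelling of intense laser beams in Kerr media, see \cite{KS,FIP}.

We begin with the standard facts. The flow conserves
\begin{align*}
\text{Mass}\quad M(u)&=\int|u|^2,\\
\text{Momentum}\quad P(u)&=\Im\int\bar u\nabla u,\\
\text{Energy}\quad E(u)&=\frac12\int|\Delta u|^2-\frac1p\int|u|^p.
\end{align*}
It is invariant under phase rotations, time translations, Euclidean motions, and the scaling $u\mapsto\nu^{d/2}u(\nu^4t,\nu x)$. The scaling preserves the mass and multiplies the energy by $\nu^4$. The Cauchy problem is locally well-posed in $H^2(\R^d)$, and if the maximal time $T$ is finite, then $\|\Delta u(t)\|_2\to\infty$ as $t\to T^-$, see \cite{BKS,Pau}.

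The critical mass $M_c$ is defined by the sharp Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\int|f|^p\le\frac p2\Big(\frac{M(f)}{M_c}\Big)^{q/2}\int|\Delta f|^2 .
\end{equation}
Optimizers exist, and after normalization they solve
\begin{equation}\label{Q}
\Delta^2Q+Q=|Q|^qQ,
\end{equation}
see \cite{FIP,BL}. An optimizer that solves \eqref{Q} is called a \emph{ground state}. It has mass $M_c$ and zero energy. Fibich, Ilan and Papanicolaou \cite{FIP} deduced from \eqref{GN} that all $H^2$ solutions with $M(u)<M_c$ are global. We ask what happens when $M(u)=M_c$. The answer has a stationary part and a dynamical part.

1) \textbf{Symmetry and nondegeneracy of ground states.}
For the Laplacian and its fractional powers below one, nondegeneracy is proved by oscillation arguments \cite{Kw,FLS}. These rely on a maximum principle, which $\Delta^2+1$ does not have. Lenzmann and Sok \cite{LS} proved radial symmetry when $p$ is an even integer, which here means $d=1,2,4$. To our knowledge, symmetry for $d=3$ and nondegeneracy were open.

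For a real ground state we set
\[
V=|Q|^q,\qquad L_+=\Delta^2+1-(q+1)V,\qquad L_-=\Delta^2+1-V .
\]

\begin{thm}\label{T1}
Let $1\le d\le4$. Up to a translation and a constant phase, every ground state $Q$ is real and radial. Moreover,
\[
\ker L_+=\operatorname{span}\{\partial_1Q,\dots,\partial_dQ\},\qquad \ker L_-=\operatorname{span}\{Q\}.
\]
\end{thm}

2) \textbf{Minimal mass blowup solutions.}
Blowup for \eqref{eq} was observed numerically in \cite{FIP,BFM}, at a speed close to the self-similar one, $\|\Delta u\|_2\sim(T-t)^{-1/2}$. Boulenger and Lenzmann \cite{BL} proved that radial solutions with negative energy blow up in finite or infinite time when $d\ge2$. The recent preprint \cite{NE} shows that the time is finite. By \eqref{GN}, such solutions have mass strictly larger than $M_c$. At the mass $M_c$ it was known that a blowup solution would have to concentrate a ground state, see for instance \cite{ZZY}, but not whether one exists.

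For the classical mass critical NLS, the pseudo-conformal symmetry produces such a solution, and Merle \cite{M93} proved that it is unique. Equation \eqref{eq} has no such symmetry. Rapha\"el and Szeftel \cite{RS} found a construction that does without it. It was extended to the half-wave equation by Krieger, Lenzmann and Rapha\"el \cite{KLR} in one dimension and by Georgiev and Li \cite{GL} in two. All three works start from a ground state that is known to be nondegenerate.

Let $\Lambda=\frac d2+x\cdot\nabla$. Given a real radial ground state $Q$, define $S$ and $\kappa$ by
\[
L_-S=\Lambda Q,\qquad (S,Q)=0,\qquad \kappa=(L_-S,S)>0 .
\]
The following is the main theorem.

\begin{thm}[Existence at the minimal mass]\label{T2}
Let $1\le d\le4$, let $Q$ be a real radial ground state, and let $E_0>0$. There are $t_0<0$ and a radial solution $u\in C([t_0,0);H^2)$ of \eqref{eq} with
\[
M(u)=M_c,\qquad E(u)=E_0,
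\]
that blows up at $T=0$. It has the form
\begin{equation}\label{form}
u(t,x)=\frac{e^{i\gamma(t)}}{\lambda(t)^{d/2}}\Big[Q+i\frac{4E_0}{\kappa}|t|S+r(t)\Big]\Big(\frac{x-\alpha(t)}{\lambda(t)}\Big)
\end{equation}
with $\alpha=0$ and $\gamma$ real, where, as $t\to0^-$,
\begin{equation}\label{laws}
\lambda(t)^2=\sqrt{\frac{8E_0}{\kappa}}\,|t|+\cO(|t|^{3/2}),\qquad \|r(t)\|_{H^2}=\cO(|t|^{5/4}).
\end{equation}
In particular,
\begin{equation}\label{speed}
\lim_{t\to0^-}|t|\,\|\Delta u(t)\|_2=\sqrt{\frac{d\kappa M_c}{32E_0}} .
\end{equation}
\end{thm}

For $d=1$ this appears to be the first example of finite-time blowup for \eqref{eq} at any mass. No other finite-time blowup regime occurs at the threshold.

\begin{thm}[Universality at the minimal mass]\label{T3}
Let $1\le d\le4$, and let $u\in C([t_0,0);H^2)$ be any solution of \eqref{eq} with $M(u)=M_c$ that blows up at $T=0$. Then $E_0:=E(u)>0$ and $P(u)=0$. There are a real radial ground state $Q$ and a point $x_0$ such that \eqref{form}--\eqref{speed} hold with $\alpha(t)=x_0+\cO(|t|^{3/2})$.
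\end{thm}

We do not prove uniqueness, either of the ground state or of the blowup solution, and we do not treat $d\ge5$.

Theorem \ref{T2} uses the strategy of \cite{GL}, which goes back to \cite{RS,KLR} and, for the compactness step, to \cite{M90}. We place the profile $Q+ibS$ close to the singular time and propagate it backwards by combining the energy with a localized virial quantity. In those papers the virial acts on the remainder, and the profile is expanded to high order in $b$. Here it acts on the whole solution. Conservation of energy bounds $b/\lambda^2$ from above, and the virial identity gives the matching lower bound. The first-order profile then suffices, which matters for $d=3$, where the nonlinearity is not smooth. This use of the virial is related to Banica's inequality \cite{Ba} and to the local virial estimate of Merle and Rapha\"el \cite{MR}.

For Theorem \ref{T1} we use trace bounds of the type introduced by Bargmann and Schwinger \cite{Bar,Sch}. The Pohozaev identities and an upper bound on $M_c$ constrain the unknown potential $V$ enough to leave no room for an extra zero mode. For Theorem \ref{T3} we split the solution into incoming and outgoing waves, as Killip, Li, Visan and Zhang \cite{KLVZ} did for radial solutions of NLS.

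Section 2 contains the proof of Theorem \ref{T1}. Sections 3 and 4 introduce the profile and the modulation parameters. Section 5 proves the virial estimate, and Section 6 integrates it backwards in time. Theorems \ref{T2} and \ref{T3} are proved in Sections 7 and 8. Two appendices contain explicit constants and coercivity estimates.

\medskip
\noindent\textbf{Notations}\\
- $(f,g)=\Re\int f\bar g$ and $\|f\|_{H^2}^2=\|\Delta f\|_2^2+\|f\|_2^2$.\\
- $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. For radial $f$ we also write $\hat f(|\xi|)$.\\
- For $d=1$, radial means even.\\
- The constants in $\lesssim$, $\sim$ and $\cO$ in Sections 3--7 depend only on $Q$ and on fixed cutoff functions.

\section{Proof of Theorem \ref{T1}}
Let $Q$ be a ground state. Equation \eqref{Q} and $E(Q)=0$ give
\begin{equation}\label{poh}
\|\Delta Q\|_2^2=\frac d4M_c,\qquad \int|Q|^p=\Big(1+\frac d4\Big)M_c .
\end{equation}
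Among the dilates of a function $f$, the quotient $\|f\|_{H^2}^2/\|f\|_p^2$ is smallest when $\|\Delta f\|_2^2=\frac d4\|f\|_2^2$. Hence \eqref{GN} is equivalent to
\begin{equation}\label{sob}
\sigma\|f\|_p^2\le\|f\|_{H^2}^2,\qquad \sigma=\Big(\Big(1+\frac d4\Big)M_c\Big)^{q/p}=\|Q\|_p^q,
\end{equation}
and equality holds for $Q$.

Elliptic regularity gives $Q\in H^5$. We also use a standard decay property. Suppose that $f\in H^4$ solves $(\Delta^2+1)f=Wf+g$, where $W$ is bounded and tends to zero at infinity, and $e^{c|x|}g\in L^2$ for some $c>0$. Then $e^{c'\langle x\rangle}f\in H^4$ for small $c'>0$. Indeed, conjugating $\Delta^2+1$ by a bounded truncation of this weight changes it by $\cO(c')$ as a map $H^4\to L^2$. This applies to $Q$ and to $\partial_jQ$.

\begin{lemma}\label{basic}
Up to a constant phase, $Q$ is real. Moreover $L_-\ge0$, $\ker L_-=\operatorname{span}\{Q\}$, and $(L_+f,f)\ge0$ for all real $f\perp Q$.
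\end{lemma}
\begin{proof}
Choose $x_0$ and the phase so that $Q(x_0)>0$, and write $Q=Q_1+iQ_2$. Then
\[
\sigma\|Q\|_p^2=\sigma\|Q_1^2+Q_2^2\|_{p/2}\le\sigma\|Q_1\|_p^2+\sigma\|Q_2\|_p^2\le\|Q\|_{H^2}^2 .
\]
Equality holds throughout, so $Q_2^2$ is a multiple of $Q_1^2$. Evaluating at $x_0$ gives $Q_2=0$.

Next, $\int Vf^2\le\sigma\|f\|_p^2\le\|f\|_{H^2}^2$, so $L_-\ge0$. If $f\in\ker L_-$, equality in H\"older's inequality shows that $|f|$ is a multiple of $|Q|$. Applied to $f-f(x_0)Q/Q(x_0)$, this shows that $f$ is a multiple of $Q$. The last claim is the second variation of $E$ at its minimizer $Q$ on $\{M=M_c\}$.
\end{proof}

We shall use Beckner's theorem \cite{Be}. If frequency space carries the measure $(2\pi)^{-d}d\xi$ and $1<r\le2$, then the Fourier transform and its inverse map $L^r$ to $L^{r'}$ with norm $A_r^d$, where $A_r^2=r^{1/r}/(r')^{1/r'}$. In particular
\begin{equation}\label{beck}
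A_{3/2}^6=\frac34,\qquad A_{4/3}^4=\frac{4}{3\sqrt3}.
\end{equation}
The next bounds come from explicit trial functions. They are proved in Appendix A.

\begin{lemma}\label{size}
If $d=2$, then $M_c\le3\sqrt2\,\pi$. If $d=4$, then $M_c\le48\pi^2$. If $d=3$, then $\|V\|_{3/2}<22$.
\end{lemma}

\subsection{Nonradial directions}
\begin{lemma}\label{nonrad}
After a translation, $Q$ is radial. Every $f\in\ker L_+$ orthogonal to $\partial_1Q,\dots,\partial_dQ$ is then radial.
\end{lemma}
\begin{proof}
\textbf{Step 1. The cases $d=1,2,4$.}
Here $p$ is an even integer. The theorem of Lenzmann and Sok \cite{LS} states that in this case every optimizer of \eqref{GN} has, after a translation and a change of phase, a Fourier transform that is nonnegative, radial and nonincreasing. The convolution power $\hat V$ has the same three properties. Both $\hat Q$ and $\hat V$ are real analytic and vanish at infinity. Hence they are positive and strictly decreasing.

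We use a Perron--Frobenius argument in frequency space, in the spirit of \cite{Al}. Let $\Pi=\{\xi_1>0\}$, and let $\eta^*$ be the reflection of $\eta$ in $\partial\Pi$. For $\xi,\eta\in\Pi$ set
\[
k(\xi,\eta)=\hat V(\xi-\eta)-\hat V(\xi-\eta^*)>0,\qquad \psi(\xi)=\xi_1\hat Q(\xi)>0 .
\]
The equation $L_+\partial_1Q=0$ reads
\[
(1+|\xi|^4)\psi(\xi)=\frac{q+1}{(2\pi)^{d}}\int_\Pi k(\xi,\eta)\psi(\eta)\,d\eta .
\]
Expanding the square, we obtain for every $f\in H^2$ that is odd in $x_1$
\begin{equation}\label{odd}
(L_+f,f)=\frac{q+1}{(2\pi)^{2d}}\iint_{\Pi\times\Pi}k(\xi,\eta)\psi(\xi)\psi(\eta)\Big|\frac{\hat f(\xi)}{\psi(\xi)}-\frac{\hat f(\eta)}{\psi(\eta)}\Big|^2d\xi\,d\eta .
\end{equation}
This is positive unless $f$ is a multiple of $\partial_1Q$. The same holds in every direction. So if $f\in\ker L_+$ is orthogonal to all $\partial_jQ$, its odd part with respect to any hyperplane through the origin vanishes. Thus $f$ is radial.

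\textbf{Step 2. The case $d=3$.}
The operator $(\Delta^2+1)^{-1}$ is convolution with
\[
G(x)=\frac{e^{-|x|/\sqrt2}\sin(|x|/\sqrt2)}{4\pi|x|}.
\]
Using $4\sin^3\tau=3\sin\tau-\sin3\tau$, we find
\[
(4\pi)^2\|G\|_3^3=\int_0^\infty e^{-3\tau}|\sin\tau|^3\frac{d\tau}\tau\le\frac14\Big(3\arctan\frac13-\frac\pi4\Big)+\frac{2e^{-3\pi}}{3\pi}<0.045 .
\]
Let $K=V^{1/2}(\Delta^2+1)^{-1}V^{1/2}$. Its squared Hilbert--Schmidt norm is $(2\pi)^{-3}\int|\hat V|^2\,\widehat{G^2}$. H\"older's inequality, \eqref{beck} and Lemma \ref{size} give
\[
\|K\|_{HS}^2\le A_{3/2}^9\|V\|_{3/2}^2\|G\|_3^2\le\Big(\frac34\Big)^{3/2}22^2\Big(\frac{0.045}{16\pi^2}\Big)^{2/3}<1.362 .
\]
The operator $K$ has the eigenvalue $1$, with eigenfunction $V^{1/2}Q$. It also has the eigenvalue $1/(q+1)=3/11$, with multiplicity $\dim\ker L_+$. Since $1+5(3/11)^2>1.371$, we conclude that
\[
\dim\ker L_+\le4 .
\]

Translate $Q$ so that $\int xQ^2=0$. For each Killing field $X=a+Bx$, with $B$ antisymmetric, we have $X\cdot\nabla Q\in\ker L_+$. These fields form a space of dimension six. So those with $X\cdot\nabla Q=0$ form a Lie algebra of dimension at least two. For such a field,
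\[
0=\int x\,X\cdot\nabla(Q^2)=-aM_c .
\]
The algebra is therefore contained in $\mathfrak{so}(3)$. As $\mathfrak{so}(3)$ has no two-dimensional subalgebra, the two are equal, and $Q$ is radial. Finally, the orthogonal complement of $\operatorname{span}\{\partial_jQ\}$ in $\ker L_+$ is a representation of $SO(3)$ of dimension at most one. Hence it consists of radial functions.
\end{proof}

\subsection{Radial directions}
Theorem \ref{T1} follows from Lemmas \ref{basic} and \ref{nonrad} and the next statement.

\begin{lemma}\label{rad}
The kernel of $L_+$ contains no nonzero radial function.
\end{lemma}
\begin{proof}
Suppose that $f\ne0$ is real and radial, and that $L_+f=0$.

\textbf{Step 1. The case $d=1$.}
Since $\hat Q>0$, we have $Q(0)>0$ and $Q''(0)<0$. Put $g=f-cQ$ with $c=f(0)/Q(0)$. Then $g(0)=g'(0)=0$, so the odd function $\tilde g=\operatorname{sgn}(x)g$ belongs to $H^2$. Moreover,
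\[
(L_+\tilde g,\tilde g)=(L_+g,g)=-qc^2\int|Q|^p\le0 .
\]
By \eqref{odd}, $\tilde g$ is a multiple of $Q'$. As $\tilde g'(0)=0$, it vanishes. Thus $f=cQ$, which is impossible because $L_+Q\neq0$.

\textbf{Step 2. A trace inequality for $d\ge2$.}
Let $j(|x||\xi|)$ be the average of $e^{ix\cdot\xi}$ over the directions of $\xi$. For $x\ne0$, evaluation at $x$ is a linear functional on the radial subspace of $H^2$, with squared norm
\[
G_0(x)=(2\pi)^{-d}\int\frac{j(|x||\xi|)^2}{1+|\xi|^4}\,d\xi .
\]
The functions $e_1=Q/\|Q\|_{H^2}$ and $e_2=f/\|f\|_{H^2}$ are eigenfunctions of $(\Delta^2+1)^{-1}V$ with eigenvalues $1$ and $1/(q+1)$. They are therefore orthonormal in $H^2$, and Bessel's inequality gives $e_1^2+e_2^2\le G_0$. Integrating against $V$, we get
\begin{equation}\label{trace}
1+\frac1{q+1}\le\int VG_0 .
\end{equation}
We show that \eqref{trace} fails for $d=2,3,4$.

For $d=2,4$ we work in frequency space. The integral $\int V(x)j(|x||\xi|)^2dx$ is the average of $\hat V(\xi-|\xi|\omega)$ over unit vectors $\omega$. Let $\vartheta$ be the angle between $\xi$ and $\omega$, and put $\tau=|\xi|\sin\frac\vartheta2$, $\zeta=|\xi|\cos\frac\vartheta2$. Then
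\begin{equation}\label{tracef}
\int VG_0=\frac{2|\mathbb S^{d-2}|}{(2\pi)^d}\int_0^\infty\!\!\int_0^\infty\frac{\hat V(2\tau)}{1+(\tau^2+\zeta^2)^2}\Big(\frac{2\tau\zeta}{\sqrt{\tau^2+\zeta^2}}\Big)^{d-2}d\zeta\,d\tau ,
\end{equation}
where $|\mathbb S^0|=2$.

\textbf{Step 3. The case $d=2$.}
Integrating \eqref{tracef} in $\zeta$ gives
\[
\int VG_0=\frac1{2\pi}\int_0^\infty\hat V(2\tau)h_2(\tau)\,d\tau,\qquad h_2(\tau)=\Im(\tau^2-i)^{-1/2}.
\]
Here
\[
2h_2^2=\frac1{(1+\tau^4)(\sqrt{1+\tau^4}+\tau^2)}\le\frac1{(1+\tau^4)(1+\tau^2)}\le\frac1{(1+\tau^3)^2}.
\]
We have $\hat V\le\int Q^4\le(\int Q^2\int Q^6)^{1/2}$. By \eqref{beck}, we also have $(2\pi)^{-2}\int\hat V^3\le\frac34(\int Q^6)^2$. In view of \eqref{poh} and Lemma \ref{size}, the function $w(\tau)=\frac2{9\pi}\hat V(2\tau)$ satisfies
\[
0\le w\le\frac2{\sqrt3},\qquad \int_0^\infty\tau w^3\,d\tau\le\frac16 .
\]
Maximizing over the admissible values of $w$ yields
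\[
\frac w{1+\tau^3}-\tau w^3\le
\begin{cases}
\frac2{\sqrt3}-\frac8{3\sqrt3}\tau,&\tau\le\frac14,\\[3pt]
\frac2{3\sqrt3}\,\tau^{-1/2}(1+\tau^3)^{-3/2},&\tau>\frac14 .
\end{cases}
\]
Since $(1+\tau^3)^{-3/2}\ge1-\frac32\tau^3$,
\[
\int_{1/4}^\infty\frac{d\tau}{\tau^{1/2}(1+\tau^3)^{3/2}}\le\frac{\Gamma(1/6)\Gamma(4/3)}{3\Gamma(3/2)}-1+\frac3{896}<0.874 .
\]
Therefore
\[
\int VG_0\le\frac9{4\sqrt2}\Big(\frac16+\frac5{12\sqrt3}+\frac{2\cdot0.874}{3\sqrt3}\Big)<1.19<1+\frac15 ,
\]
which contradicts \eqref{trace}.

\textbf{Step 4. The case $d=4$.}
We use $\frac1{s(1+s^2)}=\frac1s-\Re\frac1{s+i}$ with $s=\tau^2+\zeta^2$ in \eqref{tracef}. This gives
\[
\int VG_0=\frac1{\pi^2}\int_0^\infty\hat V(2\tau)\tau^2h_4(\tau)\,d\tau,\qquad h_4(\tau)=\Re\sqrt{\tau^2+i}-\tau .
\]
Now $\hat V\le M_c$ and $\int V^2=2M_c$. By Plancherel's theorem and Lemma \ref{size}, the function $w(\tau)=\hat V(2\tau)/(48\pi^2)$ satisfies
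\[
0\le w\le1,\qquad\int_0^\infty\tau^3w^2\,d\tau\le\frac1{48}.
\]
Since $h_4\ge2^{-1/2}-\tau$,
\[
2\tau wh_4=\tau^2w^2+h_4^2-(h_4-\tau w)^2\le\tau^2w^2+h_4^2-(2^{-1/2}-2\tau)_+^2 .
\]
We multiply by $24\tau$ and integrate. Appendix A shows that $\int_0^\infty\tau h_4^2\,d\tau=(1-\log2)/8$. Hence
\[
\int VG_0\le\frac12+3(1-\log2)-\frac18<1.30<1+\frac13 ,
\]
which contradicts \eqref{trace}.

\textbf{Step 5. The case $d=3$.}
Here $j(s)=\sin s/s$, and a residue computation gives
\[
G_0(x)=\frac{h_3(\tau)}{4\sqrt2\,\pi\tau^2},\qquad \tau=\sqrt2|x|,\qquad h_3(\tau)=1-e^{-\tau}(\cos\tau+\sin\tau).
\]
Since $h_3'=2e^{-\tau}\sin\tau$, we have $0\le h_3\le1+e^{-\pi}$. For $0<\tau\le2$,
\[
\frac{\sin\tau}\tau\le1-\frac{\tau^2}9\le\Big(1-\frac\tau3\Big)e^{\tau/3}.
\]
This says that $h_3'\le(\tau^2e^{-2\tau/3})'$, so $h_3\le\tau^2e^{-2\tau/3}$ on $[0,2]$. Consequently
\[
\int_0^\infty\frac{h_3^3}{\tau^4}\,d\tau\le\frac{1-13e^{-4}}4+\frac{(1+e^{-\pi})^3}{24}<0.238 .
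\]
Lemma \ref{size} now gives
\[
\int VG_0\le\|V\|_{3/2}\|G_0\|_3\le22\,\frac{(0.238\sqrt2\,\pi)^{1/3}}{4\sqrt2\,\pi}<1.262<1+\frac3{11},
\]
which again contradicts \eqref{trace}.
\end{proof}

\section{Approximate Blowup Profile}
From now on $Q$ is a real radial ground state. The functions $\Lambda Q$ and $\partial_jQ$ are orthogonal to $Q$.So there are unique $S,S_j\in H^4$, orthogonal to $Q$, with
\[
L_-S=\Lambda Q,\qquad L_-S_j=\partial_jQ\qquad(1\le j\le d).
\]
They decay exponentially in $H^4$. The function $S$ is radial, while $S_j$ is odd in $x_j$ and even in the other variables. Hence
\begin{equation}\label{pair}
\begin{gathered}
(\Lambda Q,S)=\kappa>0,\qquad(\partial_jQ,S_j)>0,\\
(\Lambda Q,S_j)=(\partial_jQ,S)=0,\qquad(\partial_kQ,S_j)=0\quad(k\ne j).
\end{gathered}
\end{equation}

Write $\epsilon=\epsilon_1+i\epsilon_2$. Since $p\ge4$, Taylor's formula and \eqref{Q} give, for $\|\epsilon\|_{H^2}\le1$,
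\begin{equation}\label{taylor}
2E(Q+\epsilon)+M(Q+\epsilon)-M_c=(L_+\epsilon_1,\epsilon_1)+(L_-\epsilon_2,\epsilon_2)+\cO(\|\epsilon\|_{H^2}^3).
\end{equation}

\begin{lemma}[Profile]\label{profile}
For small $b$, let
\[
Q_b=\big(1+b^2\|S\|_2^2/M_c\big)^{-1/2}(Q+ibS).
\]
Then $M(Q_b)=M_c$, $P(Q_b)=0$, and $E(Q_b)=\frac\kappa2b^2+\cO(|b|^3)$.
\end{lemma}
\begin{proof}
The first two claims follow from the normalization and from radial symmetry. For the third, apply \eqref{taylor} to $Q_b-Q=ibS+\cO_{H^2}(b^2)$.
\end{proof}

\section{Modulation Estimates}
\subsection{Decomposition of the solution}
Let $u$ be an $H^2$ solution with $M(u)=M_c$. We consider time intervals on which
\begin{equation}\label{dec}
u(t,x)=\frac{e^{i\gamma(t)}}{\lambda(t)^{d/2}}[Q+\epsilon(t)]\Big(\frac{x-\alpha(t)}{\lambda(t)}\Big),\qquad\|\epsilon(t)\|_{H^2}<\delta,
\end{equation}
with a small fixed $\delta>0$ and the conditions
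\begin{equation}\label{orth}
(\epsilon_1,S)=(\epsilon_1,S_j)=(\epsilon_2,Q)=0\qquad(1\le j\le d).
\end{equation}
By \eqref{pair} and the implicit function theorem, every function close enough to the orbit of $Q$ has a locally unique decomposition of this form. It can be continued in time as long as $u$ exists and $\|\epsilon\|_{H^2}<\delta$. The parameters are $C^1$ because $u\in C^1_tH^{-2}$. For radial solutions we have $\alpha=0$. We define
\[
b=\frac{(\epsilon_2,\Lambda Q)}\kappa,\qquad\eta=\epsilon-ibS .
\]

\begin{lemma}\label{energy}
Under \eqref{dec} and \eqref{orth}, we have $\|\epsilon\|_{H^2}^2\sim\lambda^4E(u)$. Moreover, for some $c>0$,
\begin{gather}
\kappa b^2+c\|\eta\|_{H^2}^2\le2\lambda^4E(u)+C\|\epsilon\|_{H^2}^3,\label{upper}\\
\lambda P(u)=-2(\epsilon_2,\nabla Q)+\cO(\|\epsilon\|_{H^2}^2).\label{mom}
\end{gather}
\end{lemma}
\begin{proof}
The mass constraint reads
\begin{equation}\label{mass}
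2(\epsilon_1,Q)=-\|\epsilon\|_2^2 ,
\end{equation}
and the left side of \eqref{taylor} equals $2\lambda^4E(u)$. Since $(\eta_2,L_-S)=0$,
\[
(L_-\epsilon_2,\epsilon_2)=\kappa b^2+(L_-\eta_2,\eta_2).
\]
Also $\eta_1=\epsilon_1$ and $\eta_2\perp Q$. Lemma \ref{coer} and \eqref{mass} now give \eqref{upper}. For small $\delta$, \eqref{upper} and \eqref{taylor} imply the first claim. Finally, \eqref{mom} is the expansion of $P(Q+\epsilon)=\lambda P(u)$.
\end{proof}

\subsection{Laws of the parameters}
Until the end of Section 6 we assume, in addition to \eqref{dec} and \eqref{orth}, that
\begin{equation}\label{H}
M(u)=M_c,\quad E(u)=\frac\kappa2,\quad P(u)=0,\quad\lambda\le\lambda_0,\quad|\alpha|\le\frac18,
\end{equation}
where $\lambda_0>0$ is a small constant. Lemma \ref{energy} and \eqref{mass} then give
\begin{equation}\label{sizes}
\|\epsilon\|_{H^2}+|b|\lesssim\lambda^2,\qquad|(\epsilon_1,Q)|+|(\epsilon_2,\nabla Q)|\lesssim\lambda^4 .
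\end{equation}
On $\Omega=\{|x|>1/4\}$ the rescaled ground state is exponentially small in $1/\lambda$. Therefore
\begin{equation}\label{ext}
\|\nabla^ku\|_{L^2(\Omega)}\lesssim\lambda^{2-k}\quad(k=0,1,2),\qquad\int_\Omega|u|^p\lesssim\lambda^{2p-4}\le\lambda^4 .
\end{equation}

\begin{lemma}\label{mod}
We have
\begin{equation}\label{modeq}
\lambda_t=-\frac b{\lambda^3}+\cO(\lambda),\qquad|\alpha_t|\lesssim\lambda .
\end{equation}
The assumption on $\alpha$ in \eqref{H} is not needed for this lemma.
\end{lemma}
\begin{proof}
Let $ds/dt=\lambda^{-4}$ and $v=Q+\epsilon$. In the sense of distributions,
\[
\epsilon_s=\frac{\lambda_s}\lambda\Lambda v+\frac{\alpha_s}\lambda\cdot\nabla v-i(\gamma_s-1)v+L_-\epsilon_2-iL_+\epsilon_1+N,
\]
where $\|N\|_2\lesssim\|\epsilon\|_{H^2}^2$. Put $m=|\lambda_s/\lambda|+|\alpha_s/\lambda|+|\gamma_s-1|$. We pair the equation with $S$, $S_j$ and $iQ$. By \eqref{pair} and \eqref{orth}, each of the quantities
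\[
\kappa\frac{\lambda_s}\lambda+\kappa b,\qquad(\partial_jQ,S_j)\frac{(\alpha_j)_s}\lambda+(\epsilon_2,\partial_jQ),\qquad(\gamma_s-1)M_c+(\epsilon_1,L_+Q)
\]
is $\cO(m\lambda^2+\lambda^4)$. By \eqref{sizes}, this gives first $m\lesssim\lambda^2$, and then $|\lambda_s/\lambda+b|+|\alpha_s/\lambda|\lesssim\lambda^4$. In the variable $t$ this is \eqref{modeq}.
\end{proof}

\section{Localized Virial Bounds}
Fix a smooth radial convex function $\phi$ that equals $|x|^2/2$ for $|x|\le2$ and whose radial derivative is constant for large $|x|$. All its derivatives of positive order are bounded. Fix also a smooth cutoff $0\le\chi\le1$ with $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$. Let
\[
J(t)=\Im\int\bar u\,\nabla\phi\cdot\nabla u .
\]
Neither $\phi$ nor $\chi$ depends on time.

We recall the localized virial identity, cf.\ \cite{BL}. With subscripts denoting derivatives, and summation over repeated indices,
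\begin{equation}\label{vir}
\begin{split}
J'={}&4\Re\int\phi_{jk}\bar u_{jl}u_{kl}-\frac qp\int\Delta\phi\,|u|^p\\
&+4\Re\int\phi_{jkl}\bar u_{jl}u_k+\Re\int\Delta^2\phi\,u\,\Delta\bar u .
\end{split}
\end{equation}
Indeed, $\Lambda_\phi=\nabla\phi\cdot\nabla+\frac12\Delta\phi$ is skew-adjoint, and
\[
J'=2(\Delta^2u-|u|^qu,\Lambda_\phi u),\qquad[\Delta,\Lambda_\phi]=2\partial_j\phi_{jk}\partial_k+\tfrac12\Delta^2\phi .
\]
Integration by parts gives \eqref{vir}. For $H^2$ solutions the computation is justified by mollifying the equation in $x$, since $|u|^qu\in C_tL^2$.

\begin{lemma}[Localized virial estimate]\label{virial}
Under \eqref{H},
\begin{equation}\label{Jest}
J=-2\kappa b+\cO(\lambda^3),\qquad J'\ge4\kappa\frac{b^2}{\lambda^4}-C\lambda .
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1. The value of $J$.}
With $v=Q+\epsilon$,
\[
J=\frac1\lambda\Im\int\bar v\,(\nabla\phi)(\alpha+\lambda y)\cdot\nabla v\,dy .
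\]
The term quadratic in $Q$ vanishes. The term quadratic in $\epsilon$ is $\cO(\lambda^3)$. In the mixed terms we may replace $(\nabla\phi)(\alpha+\lambda y)$ by $\alpha+\lambda y$, with an exponentially small error. They then equal
\[
-2(\epsilon_2,\Lambda Q)-\frac2\lambda\,\alpha\cdot(\epsilon_2,\nabla Q)=-2\kappa b+\cO(\lambda^3),
\]
by \eqref{sizes}.

\textbf{Step 2. Reduction to the local energy.}
The integrands in the second line of \eqref{vir} are supported in $\Omega$, so this line is $\cO(\lambda)$ by \eqref{ext}. In the same way, using $dq=8$,
\begin{gather*}
\int\chi^2|\nabla^2u|^2=\|\nabla^2(\chi u)\|_2^2+\cO(\lambda)=\|\Delta(\chi u)\|_2^2+\cO(\lambda),\\
\frac qp\int\Delta\phi\,|u|^p=\frac8p\int|\chi u|^p+\cO(\lambda^4).
\end{gather*}
The Hessian of $\phi$ is at least $\chi^2$ times the identity. Hence
\begin{equation}\label{locE}
J'\ge8E(\chi u)-C\lambda .
\end{equation}

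\textbf{Step 3. The lower bound for the local energy.}
Put $\tilde\epsilon=\chi(\alpha+\lambda y)v-Q$, so that $\lambda^4E(\chi u)=E(Q+\tilde\epsilon)$. By \eqref{sizes} and the decay of $Q$,
\[
\|\tilde\epsilon\|_{H^2}\lesssim\lambda^2,\qquad|(\tilde\epsilon_1,Q)|\lesssim\lambda^4,\qquad(\tilde\epsilon_2,\Lambda Q)=\kappa b+\cO(\lambda^4).
\]
Thus $(L_+\tilde\epsilon_1,\tilde\epsilon_1)\ge-C\lambda^6$ by Lemma \ref{coer}(i). The Cauchy--Schwarz inequality for the nonnegative form $L_-$ gives
\[
(L_-\tilde\epsilon_2,\tilde\epsilon_2)\ge\frac{(\tilde\epsilon_2,L_-S)^2}{(S,L_-S)}=\kappa b^2+\cO(\lambda^6).
\]
The cutoff does not increase the mass, so $M(Q+\tilde\epsilon)\le M_c$. Now \eqref{taylor} yields
\[
2E(Q+\tilde\epsilon)\ge\kappa b^2-C\lambda^6 .
\]
Inserting this in \eqref{locE} finishes the proof.
\end{proof}

\section{Backwards Propagation of the Blowup Regime}
We introduce the $C^1$ function
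\[
Z(t)=-\frac{J(t)}{2\kappa\lambda(t)^2}.
\]
By \eqref{sizes}, \eqref{modeq} and \eqref{Jest},
\begin{equation}\label{Z}
Z=\frac b{\lambda^2}+\cO(\lambda),\qquad|Z|\lesssim1,\qquad\lambda\lambda_t=-Z+\cO(\lambda).
\end{equation}

\begin{lemma}[Backwards propagation]\label{back}
Assume \eqref{H} and $Z\ge1/2$ on $[t_0,t_1]$. Then $\lambda$ is decreasing on this interval, and
\begin{equation}\label{mono}
Z(t_1)-C\lambda(t)\le Z(t)\le1+C\lambda(t)\qquad(t_0\le t\le t_1).
\end{equation}
Moreover, whenever $Z=1+\cO(\lambda)$, we have
\begin{equation}\label{cons}
(\lambda^2)_t=-2+\cO(\lambda),\qquad\|\epsilon-i\lambda^2S\|_{H^2}\lesssim\lambda^{5/2}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{Jest} and \eqref{Z}, the leading terms in the bound for $Z'$ cancel:
\[
Z'=-\frac{J'}{2\kappa\lambda^2}-2Z\frac{\lambda_t}\lambda\le\frac{-2Z^2+2Z^2+C_1\lambda}{\lambda^2}=\frac{C_1}\lambda .
\]
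For small $\lambda_0$ we also have $\lambda_t\le-1/(4\lambda)$. Hence $Z+4C_1\lambda$ is nonincreasing, which gives the lower bound in \eqref{mono}.

On the other hand, \eqref{upper} reads
\[
\kappa b^2+c\|\eta\|_{H^2}^2\le\kappa\lambda^4+C\lambda^6 .
\]
This gives the upper bound in \eqref{mono}. If $Z=1+\cO(\lambda)$, then $b=\lambda^2+\cO(\lambda^3)$, and the same inequality gives $\|\eta\|_{H^2}^2\lesssim\lambda^5$. Together with \eqref{Z}, this proves \eqref{cons}.
\end{proof}

\section{Construction of the minimal mass solution}
We prove Theorem \ref{T2}. By scaling we may take $E_0=\kappa/2$.

Let $U(t)=e^{-it\Delta^2}$. We need one consequence of the Strichartz estimate for the pair $L_t^{16/d}L_x^4$, see \cite{BKS,Pau}. If $I$ is a compact interval, $a\in I$, and $f\in L^\infty(I;L^{4/3})$, then
\begin{equation}\label{str}
\Big\|\int_a^tU(t-t')f(t')\,dt'\Big\|_{C(I;L^2)}\lesssim|I|^{1-d/16}\|f\|_{L^\infty(I;L^{4/3})}.
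\end{equation}

\textbf{Step 1. Uniform bounds.}
Let $b_n\to0^+$, and define $\ell_n>0$ and $t_n<0$ by
\[
\ell_n^4=\frac{2E(Q_{b_n})}\kappa,\qquad t_n=-\frac{\ell_n^2}2 .
\]
Let $u_n$ be the solution with $u_n(t_n,x)=\ell_n^{-d/2}Q_{b_n}(x/\ell_n)$. It is radial. By Lemma \ref{profile}, it has mass $M_c$, energy $\kappa/2$ and zero momentum. At time $t_n$, conditions \eqref{dec} and \eqref{orth} hold with $\lambda_n(t_n)=\ell_n$. Since $\ell_n^2=b_n+\cO(b_n^2)$, we have $Z_n(t_n)=1+\cO(\ell_n)$.

Consider the largest interval with right endpoint $t_n$ on which $u_n$ exists, \eqref{dec} holds, $\lambda_n<\lambda_0$, and $Z_n>1/2$. On this interval, Lemma \ref{back} gives $\lambda_n\ge\ell_n$ and hence $Z_n=1+\cO(\lambda_n)$. For small $\lambda_0$, integrating \eqref{cons} gives first $|t|\le\lambda_n^2\le3|t|$, and then
\begin{equation}\label{unif}
\lambda_n(t)^2=2|t|+\cO(|t|^{3/2}),\qquad\big\|\epsilon_n(t)-2i|t|S\big\|_{H^2}\lesssim|t|^{5/4}.
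\end{equation}
Set $t_0=-\lambda_0^2/4$. For $t\ge t_0$ these estimates strictly improve the conditions that define the interval, and they bound the $H^2$ norm of $u_n$. So for large $n$ they hold on all of $[t_0,t_n]$, with constants independent of $n$.

\textbf{Step 2. Compactness.}
For $R\ge1$ let $\beta_R=1-\chi(\cdot/R)$. By \eqref{ext},
\[
\Big|\frac d{dt}\int\beta_R|u_n|^2\Big|=2\Big|\Im\int\Delta u_n\,\overline{[\Delta,\beta_R]u_n}\Big|\lesssim\frac1R\|u_n\|_{H^2(\Omega)}^2\lesssim\frac1R .
\]
Integrating from $t_n$ gives $\int\beta_R|u_n(t_0)|^2\lesssim R^{-1}+\ell_n^4$. The sequence $u_n(t_0)$ is also bounded in $H^2$. A subsequence therefore converges in $L^2$ to a radial function $u_0\in H^2$ of mass $M_c$.

Let $u$ be the maximal solution with $u(t_0)=u_0$. We have
\[
\big\||u_n|^qu_n-|u|^qu\big\|_{4/3}\lesssim\big(\|u_n\|_{H^2}^q+\|u\|_{H^2}^q\big)\|u_n-u\|_2 .
\]
Iterating \eqref{str} on short intervals shows that $u_n(t)\to u(t)$ in $L^2$ for every $t\in[t_0,0)$ in the lifespan of $u$. The convergence is also weak in $H^2$, so $\|u(t)\|_{H^2}\lesssim1/|t|$. Thus $u$ exists on $[t_0,0)$.

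\textbf{Step 3. Conclusion.}
Fix $t\in[t_0,0)$, and pass to a further subsequence along which $\lambda_n(t)$ and $e^{i\gamma_n(t)}$ converge. By weak lower semicontinuity, $u(t)$ has a decomposition that satisfies \eqref{unif}. This is \eqref{form}--\eqref{laws}. The limit \eqref{speed} follows from \eqref{poh}. Finally, \eqref{taylor} gives
\[
2\lambda(t)^4E(u)=4\kappa t^2+\cO(|t|^{9/4}).
\]
Dividing by $t^2$ and letting $t\to0^-$, we obtain $E(u)=\kappa/2$. \qed

\section{Proof of Theorem \ref{T3}}
Let $u$ be as in Theorem \ref{T3}. In this section the constants may depend on $u$.

\textbf{Step 1. Decomposition near the blowup time.}
Take $t_n\to0^-$. Rescale $u(t_n)$, preserving its mass, to a function $v_n$ with $\|\Delta v_n\|_2^2=dM_c/4$. Then $E(v_n)\to0$. Hence both $\|v_n\|_{H^2}^2$ and $\int|v_n|^p$ tend to $(1+d/4)M_c$, and $(v_n)$ is an optimizing sequence for \eqref{sob}. Normalized optimizing sequences for this subcritical inequality are precompact in $H^2$ up to translations \cite{Li}. The limit of a translated subsequence is thus a ground state. By Theorem \ref{T1}, it equals a real radial ground state $Q$ up to translation and phase.

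So \eqref{dec} and \eqref{orth} hold at $t_n$ for large $n$. As long as they persist, we have $\lambda^2\sim\|\Delta u\|_2^{-1}$ and, by Lemma \ref{energy}, $\|\epsilon\|_{H^2}^2\sim\lambda^4E(u)$. Since $\|\Delta u(t)\|_2\to\infty$, the decomposition persists up to time $0$ if $n$ is large, and $\lambda(t)\to0$.

If $E(u)=0$, then $\epsilon=0$, so $u$ is a standing wave and does not blow up. Hence $E(u)>0$, and we rescale so that $E(u)=\kappa/2$. By \eqref{mom}, $|P(u)|\lesssim\lambda(t)$, so $P(u)=0$. Lemma \ref{mod} gives $|(\lambda^2)_t|\lesssim1$ and $|\alpha_t|\lesssim\lambda$. Therefore
\begin{equation}\label{rough}
\lambda^2\lesssim|t|,\qquad\alpha(t)=x_0+\cO(|t|^{3/2})
\end{equation}
for some $x_0$. We translate $x_0$ to the origin and move $t_0$ closer to $0$. Then \eqref{H} holds on $[t_0,0)$.

\textbf{Step 2. The exterior energy tends to zero.}
We claim that
\begin{equation}\label{van}
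\|u(t)\|_{H^2(|x|>2)}\to0\qquad\text{as }t\to0^- .
\end{equation}
Let $\psi$ be smooth, supported in $\Omega$, and equal to $1$ for $|x|\ge1/2$. By \eqref{ext}, the function $w=\psi u$ is bounded in $H^2$ and tends to zero in $L^2$. It solves
\[
iw_t=\Delta^2w+f+g,\qquad f=-\psi|u|^qu,\qquad g=[\psi,\Delta^2]u .
\]
The term $g$ is bounded in $H^{-3}$ and supported in $\{|x|\le1/2\}$. The term $f$ is bounded in $W^{2,4/3}$. This follows from \eqref{ext}, because $q\ge2$ and $H^2(\Omega)$ embeds in $W^{1,4}(\Omega)$ and in $L^r(\Omega)$ for $2\le r<\infty$.

We write Duhamel's formula once from $t_0$ and once from $0$:
\begin{equation}\label{duh}
w(t)=w_-(t)-i\int_{t_0}^tU(t-t')g\,dt'=w_+(t)+i\int_t^0U(t-t')g\,dt' .
\end{equation}
Here $w_\pm$ collect the contributions of $w(t_0)$ and of $f$. By \eqref{str}, they belong to $C([t_0,0];H^2)$.

Let $\beta=1-\chi$. Choose a smooth $\omega$ with $\omega(s)+\omega(-s)=1$ and $\omega(s)=0$ for $s\le-1/2$. The symbols
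\[
a_\pm(x,\xi)=\beta(x)\beta(\xi)\,\omega\Big(\pm\frac{x\cdot\xi}{|x||\xi|}\Big)
\]
belong to $S^0_{1,0}$. The operators $a_\pm(x,D)$ are therefore bounded on $L^2$ and on $H^2$. For $\tau\ge0$, the kernel of $a_-(x,D)U(\tau)$ is the oscillatory integral
\[
(2\pi)^{-d}\int e^{i\Phi}a_-(x,\xi)\,d\xi,\qquad\Phi=(x-y)\cdot\xi-\tau|\xi|^4 .
\]
Put $\rho=4\tau|\xi|^3$. On the support of $a_-$ we have $|x|,|\xi|\ge1$ and
\[
\big|x-4\tau|\xi|^2\xi\big|^2\ge|x|^2-\rho|x|+\rho^2\ge\frac34\max(|x|,\rho)^2 .
\]
Thus, for $|y|\le3/4$,
\[
|\nabla_\xi\Phi|\gtrsim|x|+\rho,\qquad|\nabla_\xi^k\Phi|\lesssim|\nabla_\xi\Phi|\,|\xi|^{1-k}\quad(k\ge2).
\]
Each integration by parts in $\xi$ gains a factor $(|x||\xi|)^{-1}$. So for $|y|\le3/4$ the kernel and all its derivatives in $x$ and $y$ are $\cO(\langle x\rangle^{-N})$ for every $N$, uniformly in $\tau\ge0$. The same holds for $a_+(x,D)U(\tau)$ with $\tau\le0$.

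Apply $a_-(x,D)$ to the first expression in \eqref{duh} and $a_+(x,D)$ to the second. The terms that contain $g$ are bounded in the Schwartz class. It follows that the two families $a_\pm(x,D)w(t)$ are precompact in $H^2$. They tend to zero in $L^2$, and hence in $H^2$. Since
\[
\beta u=a_+(x,D)w+a_-(x,D)w+\beta\,\chi(D)w
\]
and $\|\chi(D)w\|_{H^2}\lesssim\|w\|_2$, this proves \eqref{van}.

\textbf{Step 3. The blowup law.}
In the region $|x|\le2$ we have $\phi=|x|^2/2$. Hence \eqref{vir} and \eqref{van} give
\[
J'=8E(u)+o(1)=4\kappa+o(1).
\]
Also $|J|\lesssim\lambda^2\to0$, so $J=-4\kappa|t|+o(|t|)$. By \eqref{Jest} and \eqref{rough}, $b=2|t|+o(|t|)$. Then \eqref{modeq} gives $(\lambda^4)_t=-8|t|+o(|t|)$, that is, $\lambda^2=2|t|+o(|t|)$. Thus $Z(t)\to1$.

We now let $t_1\to0^-$ in \eqref{mono} and obtain $Z=1+\cO(\lambda)$. The estimates \eqref{cons} give \eqref{form} and \eqref{laws}, and \eqref{speed} follows from \eqref{poh}. \qed

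\appendix
\section{Explicit constants}
\begin{proof}[Proof of Lemma \ref{size}]
Testing \eqref{GN} with a Gaussian gives
\[
M_c\le M_*:=\Big[\Big(1+\frac4d\Big)^{1+d/2}\frac{d(d+2)\pi^2}4\Big]^{d/4}.
\]
This proves the claims for $d=2$ and $d=4$.

Let $d=3$, so that $M_*<73.487$. Put
\[
s=\frac{|x|^2}{\sqrt5},\qquad g=e^{-s/2},\qquad f=(s^2-3s+78)g .
\]
Since $\|\Delta g\|_2^2=\frac34\|g\|_2^2$, we have $\|g\|_{H^2}^2/\|g\|_p^2=(\frac74M_*)^{4/7}$. A direct computation gives
\[
\sqrt5\,\Delta f=(s^3-14s^2+119s-252)g .
\]
The mean of $s^n$ with respect to the weight $g^2$ is $\Gamma(n+\frac32)/\Gamma(\frac32)$. With respect to $g^p$, it is $(3/7)^n$ times this number. Hence
\[
\frac{\|f\|_{H^2}^2}{\|g\|_2^2}=\frac{656775}{64},\qquad\frac{\|f\|_p}{\|g\|_p}\ge\frac{\int fg^{p-1}}{\int g^p}=\frac{15045}{196}.
\]
So $\|f\|_{H^2}^2/\|f\|_p^2$ is less than $0.99524$ times the same quotient for $g$. By \eqref{sob},
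\[
M_c\le0.99524^{7/4}M_*<72.88 .
\]
We now apply \eqref{beck} with $r=4/3$, then H\"older's inequality with the weight $1+\frac45|\xi|^4$, and then \eqref{poh}:
\begin{align*}
\int V^{3/2}=\int Q^4&\le A_{4/3}^{12}\Big(\|Q\|_2^2+\frac45\|\Delta Q\|_2^2\Big)^2\frac1{(2\pi)^3}\int\frac{d\xi}{(1+\frac45|\xi|^4)^2}\\
&=\frac{64}{81\sqrt3}\Big(\frac85M_c\Big)^2\Big(\frac54\Big)^{3/4}\frac{\sqrt2}{32\pi}<103.17<22^{3/2}.\qedhere
\end{align*}
\end{proof}

It remains to evaluate the integral used for $d=4$. We have
\[
h_4^2=\frac12\sqrt{\tau^4+1}+\frac32\tau^2-2\tau\,\Re\sqrt{\tau^2+i}.
\]
The elementary primitives give, as $R\to\infty$,
\begin{align*}
\int_0^R\tau\sqrt{\tau^4+1}\,d\tau&=\frac{R^4}4+\frac18+\frac14\log(2R^2)+o(1),\\
\Re\int_0^R\tau^2\sqrt{\tau^2+i}\,d\tau&=\frac{R^4}4-\frac1{32}+\frac18\log(2R)+o(1).
\end{align*}
Therefore $\int_0^\infty\tau h_4^2\,d\tau=(1-\log2)/8$.

\section{Coercivity of the linearized energy}
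Once Theorem \ref{T1} is known, the following estimates are obtained as in Weinstein's work on NLS \cite{We}.

\begin{lemma}\label{coer}
There are $c,C>0$ such that, for real $f\in H^2$:
\begin{enumerate}
\item[(i)] $(L_+f,f)\ge-C|(f,Q)|\,\|f\|_2$;
\item[(ii)] $(L_+f,f)\ge c\|f\|_{H^2}^2-C(f,Q)^2$ if $f\perp S,S_1,\dots,S_d$;
\item[(iii)] $(L_-f,f)\ge c\|f\|_{H^2}^2$ if $f\perp Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $f=f^\perp+aQ$ with $f^\perp\perp Q$. Part (i) follows from Lemma \ref{basic} and $L_+Q\in L^2$. Since $Q$ is orthogonal to $S$ and to all $S_j$, the same splitting reduces (ii) to the case $f\perp Q$.

Suppose that (ii) fails in that case. Then there are $f_n\perp Q,S,S_j$ with $\|f_n\|_{H^2}=1$ and $(L_+f_n,f_n)\to0$. Since $V$ decays, a weak limit $f$ satisfies $(q+1)\int Vf^2=1$ and $(L_+f,f)\le0$. So $f\ne0$ is a null vector of the nonnegative form $L_+$ on $Q^\perp$. This means that $L_+f$ is a multiple of $Q$. Rescaling \eqref{Q} gives $L_+\Lambda Q=-4Q$. By Theorem \ref{T1}, $f$ is therefore a combination of $\Lambda Q$ and the $\partial_jQ$. Now \eqref{pair} forces $f=0$, a contradiction.

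Part (iii) follows by the same argument from $L_-\ge0$ and $\ker L_-=\operatorname{span}\{Q\}$.
\end{proof}

\end{document}
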